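# Completeness of the conservation laws of the XXZ chain at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** All translation-invariant conserved charges of the infinite XXZ chain with finite susceptibility at infinite temperature are determined, at every root of unity other than the free fermion point. They form the closed span of the logarithmic derivatives of finitely many families of fused transfer matrices and of Korff's auxiliary matrices. Charges which do not preserve the total spin exist only when the order $N$ of $q$ is odd. They change the spin by $\pm N$ and come from semi-cyclic auxiliary spaces. Consequently the Mazur bound formed with these charges is an equality for every local observable. The proof uses neither the Bethe ansatz nor the string hypothesis. A conserved charge defines positive harmonic functions on families of unitary auxiliary spaces, and it is recovered from their boundary values.

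## 1 Introduction

The XXZ chain

$$H=\sum_x h_{x,x+1},\qquad h=\sigma^+\otimes\sigma^-+\sigma^-\otimes\sigma^++\tfrac{q+q^{-1}}4(\sigma^z\otimes\sigma^z-1),\tag{1}$$

commutes with the six-vertex transfer matrix and so has infinitely many local conservation laws. At roots of unity its symmetry is larger and non-abelian [1]. Korff [2], following Bazhanov and Stroganov [3], described this symmetry by auxiliary matrices built on the nilpotent, semi-cyclic and cyclic representations of $U_q(sl_2)$. Besides the spectral variable they have three parameters when the order $N$ of $q$ is odd, and one when it is even.

These representations later turned out to govern transport in the infinite chain. Derivatives of the auxiliary matrices, and of the fused transfer matrices, are extensive conserved quantities which the local ones do not span [4–8]. By Mazur's inequality [9], any list of charges bounds the long-time average of an autocorrelation function from below. The bounds are all exact only if the list is complete. Completeness is also the basic assumption behind generalized Gibbs ensembles and generalized hydrodynamics.

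The main result of this article is that, at infinite temperature, the fused transfer matrices and the auxiliary matrices produce all conservation laws. No decay is assumed of a charge beyond finiteness of its susceptibility.

### 1.1 Definitions and conventions

Let $q=e^{i\gamma}$ and $\gamma=\pi l/m$, with $0<l<m$ coprime and $m\ge3$. Thus $N=m$ is odd if $l$ is even, and $N=2m$ if $l$ is odd. The symbol $\operatorname{tr}$ denotes a trace or partial trace normalized by $\operatorname{tr}1=1$. We put $(a,b)=\operatorname{tr}ab$ and $\langle a,b\rangle=\operatorname{tr}a^*b$.

Let $\mathcal K$ be the Hilbert space completion of the local observables on the sites $1,2,\dots$, and let $\Sigma b=1\otimes b$ be the shift. Its adjoint traces out site 1 and relabels the others. The space

$$\mathcal H=\ker\Sigma^*$$

is spanned by the Pauli strings which begin at site 1. For a local observable $b$ on $\mathbb Z$, define $[b]\in\mathcal H$ by dropping its scalar part and translating each Pauli string so that it begins at site 1. With $\tau$ the translation,

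$$\langle[a],[b]\rangle=\sum_x\big(\operatorname{tr}(a^*\tau^xb)-\operatorname{tr}a^*\operatorname{tr}b\big).$$

So $\mathcal H$ is the space of extensive observables of finite susceptibility, also called pseudolocal [10]. Time evolution induces a unitary group on $\mathcal H$. Its fixed vectors form the space $\mathcal Q$ of *conserved charges*.

### 1.2 Auxiliary spaces and their charges

A *line* is a finite-dimensional space $W$ with an invertible $L\in\operatorname{End}(W\otimes\mathbb C^2)$. The product $W_1\otimes W_2$ carries $L^{(1)}L^{(2)}$. On a space with basis $|0\rangle,\dots,|d-1\rangle$ put

$$L_\nu(u)=\begin{pmatrix}A&F\\F^t&D\end{pmatrix},\qquad
\begin{aligned}A|j\rangle&=\sinh\big(u+i\gamma(\tfrac\nu2-j)\big)|j\rangle,\\ D|j\rangle&=\sinh\big(u-i\gamma(\tfrac\nu2-1-j)\big)|j\rangle,\end{aligned}\tag{2}$$

where $F|j-1\rangle=f_j|j\rangle$ for $0<j<d$, $F|d-1\rangle=0$, and $f_j^2=-\sin j\gamma\,\sin(\nu-j)\gamma$. The spin is $S|j\rangle=(\frac{d-1}2-j)|j\rangle$.

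Starting from $0/1$ and $1/1$, take mediants of fractions, always keeping the interval that contains $l/m$. This gives a finite list $\mathcal F=(1/2,\dots,l/m)$. We use two kinds of lines:

- for $r=a/n\in\mathcal F$, the fused line $V_r(u)$, given by $L_n(u+i\pi\frac{a-1}2)$ with $d=n$;
- the nilpotent line $\Lambda(\theta,c)$, given by $L_\nu(\theta+i\pi\frac{l-1}2)$ with $d=m$ and $\nu\gamma=\pi l+2c$.

Note that $\Lambda(\theta,0)=V_{l/m}(\theta)$. For even $l$ we have $q^m=1$. Adding a multiple of $|0\rangle\langle m-1|\otimes\sigma^+$, or of its transpose, then makes this line semi-cyclic and preserves the Yang–Baxter equation. The nilpotent and semi-cyclic lines are auxiliary spaces of [2].

Given a line and a variation $\dot L$, let $T=L_M\cdots L_{-M}$. Define the logarithmic derivative $X(\dot L)\in\mathcal H$ by

$$(X(\dot L),[b])=\lim_{M\to\infty}\operatorname{tr}(b\,T^{-1}\dot T),\qquad b\text{ local and traceless}.\tag{3}$$

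Its existence is part of the theorem.

### 1.3 The main result

**Theorem.** *The space $\mathcal Q$ is the closed span of the following charges, with $\theta\in\mathbb R$:*

*(a) $X(\partial_\theta L)$ for the lines $V_r(\theta)$, $r\in\mathcal F$;*

*(b) $X(\partial_\theta L)$ for the lines $\Lambda(\theta,c)$, $|c|<\pi/2m$;*

*(c) if $N$ is odd, $Y^+(\theta)=X(|0\rangle\langle m-1|\otimes\sigma^+)$ for the line $V_{l/m}(\theta)$, and its spin reversal $Y^-(\theta)$.*

Let $P$ be the orthogonal projection onto this span. The mean ergodic theorem gives the following consequence.

**Corollary.** *For all local observables $a,b$,*

$$\lim_{t\to\infty}\frac1t\int_0^t\sum_x\big(\operatorname{tr}(a^*\tau^xb(t'))-\operatorname{tr}a^*\operatorname{tr}b\big)\,dt'=\langle P[a],P[b]\rangle .$$

*In particular, every infinite-temperature Drude weight equals its Mazur bound.*

### 1.4 Previous results in the literature

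Charges from nilpotent representations were found in [4–6], from fused representations in [7], and from semi-cyclic ones in [8]. Prosen and Ilievski conjectured that their charges saturate the Mazur bound for the spin current [5]. The case for completeness made in [11, 12] compares the charges with the string densities of the thermodynamic Bethe ansatz, and so rests on the string hypothesis. The non-abelian algebra of the semi-cyclic transfer matrices is studied in [13].

The denominators in $\mathcal F$ are the Takahashi–Suzuki numbers [14], and relation (4) below is the $T$-system of Kuniba, Sakai and Suzuki [15]. Section 6.1 is a form of the string–charge duality [16]. The notion of absorption in Section 3 is the asymptotic completeness of Kümmerer and Maassen [17]. Positive forms defined by $R$-matrices at conjugate spectral parameters were used, for another purpose, in [18].

### 1.5 Outline of the article

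Section 2 recalls fusion and introduces a unitary "complementary series" of lines. Section 3 attaches to each line a positive quadratic form on $\mathcal H$. Section 4 computes its limit at the end of the complementary series, and contains the main estimate. Section 5 deduces a Parseval identity for conserved charges, and Section 6 proves the theorem. Section 7 gives an example and Section 8 the conclusions.

## 2 Fusion at roots of unity: a reminder

### 2.1 Unitary lines

For a fraction $r=a/n$ put $\eta_r=n\gamma-\pi a$. Each $r\in\mathcal F$ is the mediant of two parents, whose $\eta$'s have opposite signs and sum to $\eta_r$. Let $p_r$ be the smaller of their absolute values, and $k$ the denominator of the parent attaining it.

If $r\ne l/m$, the other parent has denominator $n-k$ and the successor of $r$ has denominator $n+k$. We label these three fractions by their denominators. Lines with denominator 1 are one-dimensional. If $r=l/m$, both parents have $|\eta|=\pi/m$, and we call their denominators $n'\neq n''$.

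An integer pair $(j,b)$ with $0<j<n$ is an integer combination of the two parents, and the product of the coefficients is at most zero. It follows that

$$p_r=\min_{0<j<n}\operatorname{dist}(j\gamma,\pi\mathbb Z)<\pi/2,\qquad |\eta_r|<p_k\quad(k>1).$$

Call a line *unitary* if $L$ is a multiple of a unitary operator for some inner product on $W$. Its entries then generate a $*$-algebra, so $W$ is semisimple.

No $\sin j\gamma$ with $0<j<n$ vanishes while $\gamma/\pi$ lies strictly between the parents of $r$. Evaluating at $\gamma=\pi a/n$ shows that all $f_j^2$ have the sign $(-1)^a$. Choose the $f_j$ on one half-axis. The $2\times2$ blocks of (2) then show that $V_r(\theta)$ is unitary for real $\theta$. The same holds for $\Lambda(\theta,c)$ when $|c|\le\pi/2m$. These lines are symmetric under spin reversal, and $L_n(u)^{-1}\propto L_n(-u)$.

### 2.2 Intertwiners and the complementary series

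We use the following standard facts [19, 20].

The line $L_n(u)$ is fused from $n-1$ copies of $L_2$, with parameters $u+i\gamma(j-n/2)$. Its $R$-matrix with another solution of the Yang–Baxter equation is a product of $L$-operators of that solution, restricted to the fused space. In particular $R_{rr}(w)$, normalized on the top vector, is such a product divided by $\prod_{j=1}^{n-1}\sinh(w+ij\gamma)$. Its braid form satisfies $\check R(0)=1$ and $\check R(w)\check R(-w)=1$. Finally, $R_{rr'}(w)$ is unitary for real $w$, by Schur's lemma and generic irreducibility.

These facts pass from generic $\gamma$ to our root of unity by continuity, because only the numbers $\sin j\gamma$ with $0<j<m$ have to be inverted.

Define the *complementary series*

$$W_r(\theta,c)=V_r(\theta+ic)\otimes V_r(\theta-ic),\qquad |c|<p_r/2 .$$

In this range $\check R(2ic)$ is Hermitian and invertible, and it equals 1 at $c=0$. Hence it is positive. For $V_r$ we have $L(\bar u)^*\propto L(u)^{-1}$, so the Yang–Baxter equation gives $L^*\check R(2ic)L\propto\check R(2ic)$ for $W_r$. Thus $W_r(\theta,c)$ is unitary.

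The same computation shows that the $R$-matrices among these lines and the $V_{r'}(\theta')$ are unitary wherever they are regular. Also $W_r(\theta,c)\cong W_r(\theta,-c)$.

### 2.3 Decomposing the tensor product

Let $[W]$ denote the transfer matrices of $W$ on all inhomogeneous chains with diagonal twist. This is the character of $W$, so it determines the composition factors and their spin grading.

For the highest weight module ($d=\infty$) the transfer matrix factorizes into commuting functions of $u+i\nu\gamma/2$ and $u-i\nu\gamma/2$ [21]. This has two known consequences [15, 20, 21]:

$$[W_r(\theta,p_r/2)]=[V_{n-k}(\theta)\otimes V_{n+k}(\theta)]+[W_k(\theta,\eta_r/2)]\qquad(r\ne l/m),\tag{4}$$

$$[W_{l/m}(\theta,c)]=[\Lambda(\theta,c)\otimes\Lambda(\theta,-c)].\tag{5}$$

In (4) the $L$-operator of a summand may carry an irrelevant sign. In terms of (2), and with $u-\theta\in\frac{i\pi}2\mathbb Z$, the three terms are $L_n(u+\frac{ik\gamma}2)L_n(u-\frac{ik\gamma}2)$, $L_{n-k}(u)L_{n+k}(u)$ and $L_k(u+\frac{in\gamma}2)L_k(u-\frac{in\gamma}2)$. For $|c|<\pi/2m$ both lines in (5) are semisimple, hence isomorphic.

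At $c=\pm\pi/2m$ one $f_j$ vanishes, and $\Lambda$ splits into $V_{n'}(\theta)$ and $V_{n''}(\theta)$. Their $L$-operators are multiplied on the left by a constant and possibly by $\sigma^z$. In a product such a $\sigma^z$ can be moved to the far left by conjugating with $(-1)^S$.

We call the summands at the boundary *blocks*. There are two, of different dimensions, in (4) and for $\Lambda$. For $W_{l/m}$ there are four. Their dimensions are $n'^2,n''^2,n'n'',n'n''$, and their spins are centred at $0,0,m/2,-m/2$. By (2), the last two agree up to isomorphism and the factor $(-1)^l$ in $L$. For odd $l$, the eigenvalue of $A$ on the top vector distinguishes them.

## 3 Sweeping a line through the chain

### 3.1 Absorbing lines

Let $\operatorname{End}_0W$ be the traceless matrices and $\mathcal K_W=\operatorname{End}_0W\otimes\mathcal K$. On $\operatorname{End}W\otimes\mathcal K$ define

$$\mathcal TZ=\Sigma^*(L_1ZL_1^{-1}).$$

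This maps $\mathcal K_W$ and $1\otimes\mathcal H$ into $\mathcal K_W$. It is unchanged if $L$ is multiplied on the left by a scalar or by $\sigma^z$.

Let the line be unitary. Put $T_M=L_M\cdots L_1$ and $\ell_M(y)=\operatorname{tr}_W(T_M^{-1}yT_M)$. Taking adjoints gives

$$\|\mathcal T^M|_{\mathcal K_W}\|^2=\max\{1-\|\ell_M(y)\|^2:\ y\in\operatorname{End}_0W,\ \|y\|=1\}.\tag{6}$$

Tracing out site 1 turns $\ell_M$ into $\ell_{M-1}$. So, with sites counted from the right, $\ell_M(y)$ converges to a limit $\ell(y)$. Likewise $\Omega Z=\lim\operatorname{tr}_W(T_MZT_M^{-1})$ exists in $\mathcal K$, and $\Omega\mathcal T=\Sigma^*\Omega$.

Call the line *absorbing* if $\ell$ and $\Omega$ are isometries. By (6), this means that $\mathcal T$ has spectral radius less than one on $\mathcal K_W$, both for $L$ and for $L^{-1}$. An absorbing line is irreducible, since $\ell(y)=\operatorname{tr}y$ when $y$ commutes with $L$.

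For an absorbing line put $\mathcal G=(1-\mathcal T)^{-1}$ on $\mathcal K_W$. For $\xi\in\mathcal H$ let $\Psi\xi=\sum_{j\ge1}\mathcal T^j(1\otimes\xi)$. It is the unique solution in $\mathcal K_W$ of

$$\Psi\xi=\mathcal T(\Psi\xi+1\otimes\xi).\tag{7}$$

Applying $\Omega$ to (7) shows that

$$\Omega(\Psi\xi+1\otimes\xi)=\Theta\xi+\Sigma\Omega\Psi\xi\quad\text{with }\Theta\xi\in\mathcal H.\tag{8}$$

Comparing norms, $\Theta$ is an isometry. It represents conjugation by the transfer matrix: for $b\in\mathcal H$ supported on the first $M$ sites,

$$\langle b,\Theta\xi\rangle=(T_M^{-1}b^*T_M,\ \Psi\xi+1\otimes\xi).\tag{9}$$

Expanding $\dot T$ in (3) by the Leibniz rule gives

$$(X(\dot L),\xi)=(L_1^{-1}\dot L_1,\ \Psi\xi+1\otimes\xi),\tag{10}$$

so $X(\dot L)$ exists in $\mathcal H$. We write

$$E(\xi)=\|\Psi\xi\|^2=(\Psi\xi^*,\Psi\xi),\qquad \varrho(\xi)=\operatorname{tr}_{\rm sites}\Psi\xi,\qquad x(\xi)=(X(\partial_\theta L),\xi).$$

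The bilinear formula for $E$ does not involve the inner product of $W$, and neither do (9) and (10). All three therefore extend holomorphically to the lines near an absorbing one.

**Lemma 1.** *A product of absorbing lines is absorbing, and*

$$\Theta_{12}=\Theta_1\Theta_2,\qquad E_{12}(\xi)=E_1(\Theta_2\xi)+E_2(\xi),\qquad x_{12}(\xi)=x_1(\Theta_2\xi)+x_2(\xi),$$

$$\operatorname{tr}_{W_1}\Psi_{12}\xi=\Psi_2\xi,\qquad\operatorname{tr}_{W_2}\varrho_{12}(\xi)=\varrho_1(\Theta_2\xi).$$

*Proof.* We have $\Omega_{12}=\Omega_1(\mathrm{id}\otimes\Omega_2)$, and similarly for the inverse line. This proves absorption.

By (8), $\psi=\Omega\Psi\xi$ is the only vector orthogonal to 1 with $\Omega(1\otimes\xi)+(1-\Sigma)\psi\in\mathcal H$. Since $\Omega_1(1\otimes\,\cdot\,)$ commutes with $\Sigma$, the vector $\Omega_1(\Psi_1\Theta_2\xi+1\otimes\Omega_2\Psi_2\xi)$ has this property for the product. The resulting element of $\mathcal H$ is $\Theta_1\Theta_2\xi$. Hence

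$$(\mathrm{id}\otimes\Omega_2)\Psi_{12}\xi=\Psi_1\Theta_2\xi+1\otimes\Omega_2\Psi_2\xi .$$

The two terms are orthogonal. Take norms and partial traces, and use (8) and (10) for $x_{12}$. ∎

### 3.2 The rate of absorption

**Lemma 2.** *The lines $V_r(\theta)$, $W_r(\theta,c)$ and $\Lambda(\theta,c)$ are absorbing, for $c$ in the open ranges above. For the last two, with $\theta$ in a compact set, $\|\mathcal G\|\le C/\varepsilon$, where $\varepsilon$ is the distance of $c$ from the end of its range.*

*Proof.* Fix $W=W_r(\theta,c)$. For a second line $U$, the map $y\mapsto R_{WU}^{-1}(y\otimes1)R_{WU}$ induces an element $M_U$ of $\operatorname{End}(\operatorname{End}W/\mathbb C1)\otimes\operatorname{End}U$. Put $\Gamma_U=\operatorname{tr}_U(M_U^{(1)}M_U^{(2)})$, and let it act on bilinear forms on $\operatorname{End}W/\mathbb C1$. This is a transfer matrix with auxiliary space $U$. So the $\Gamma_U$ commute, multiply under tensor products, and satisfy (4) with each summand weighted by its share of the dimension.

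Let $\beta(y,y')=(y,y')-\operatorname{tr}y\operatorname{tr}y'$. If $R_{WU}$ is unitary, then $\Gamma_U$ preserves positive Hermitian forms and $\Gamma_U\beta\le\beta$. Its powers are therefore bounded by an absolute constant. A site of the chain is $U=V_{1/2}(0)$, and for this $U$ the quantity maximized in (6) is $(\Gamma_U^M\beta)(y^*,y)$.

Take a joint eigenvector, with eigenvalue $\lambda_{r'}(v)$ for $U=V_{r'}(v)$. Put

$$\phi_{r'}(v)=\lambda_{r'}(v)\overline{\lambda_{r'}(\bar v)} .$$

This function is meromorphic. Unitarity of the complementary series gives $|\phi_{r'}|\le1$ for $|\operatorname{Im}v|<p_{r'}/2$.

Now $R_{WW}$ is the permutation, so $\Gamma_W=0$. Thus $\phi_r(\theta+ic)=0$. The Schwarz–Pick lemma gives $1-|\lambda_r(t)|\ge\varepsilon/C$ for real $t$ in a compact set.

This bound passes from a fraction to its predecessor $r'$. Indeed, by (4), $1-|\phi_{r'}|$ is at least a constant times $1-|\lambda_r|$ on the boundary of the strip, and $|\phi_{r'}|$ is subharmonic. After finitely many steps we obtain $|\lambda_{1/2}(0)|\le1-\varepsilon/C$.

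A matrix of fixed size, with powers bounded by a fixed constant and spectrum in the open unit disc, satisfies $\|(1-\Gamma)^{-1}\|\le C/\operatorname{dist}(1,\operatorname{Spec}\Gamma)$ [22]. As $\Gamma^M\beta$ decreases with $M$, the quantity (6) is at most $C/(\varepsilon M)$. So $\|\mathcal T^M\|\le\frac12$ for some $M=O(1/\varepsilon)$, and $\|\mathcal G\|\le C/\varepsilon$.

The complementary series is closed under inversion of $L$, up to scalars and isomorphism, so $W$ is absorbing. For a product, $\mathcal T_{12}^*(1\otimes Z)=1\otimes\mathcal T_2^*Z$. The claims for $V_r$ and $\Lambda$ follow from the case $c=0$ and from (5), with both signs of $c$. ∎

In particular, all blocks in Section 2.3 are absorbing and irreducible.

**Lemma 3.** *For $V_{1/2}(\theta)$ and any $\xi\in\mathcal H$, we have $E(\xi)=\|\xi\|^2$ at $\theta=0$, and $E(\xi)=o(e^{2|\theta|})$ as $|\theta|\to\infty$.*

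*Proof.* At $\theta=0$, $L$ is a multiple of the permutation, which gives the first claim.

Let $t=\sin^2\gamma/(\sinh^2\theta+\sin^2\gamma)$. The forms $\Gamma^M\beta$ are diagonal in the basis $\sigma^z,\sigma^\pm$. They are the survival probabilities of a Markov chain with two states, $z$ and $\pm$. Direct computation gives the following probabilities:

- the state $z$ is kept with probability $(1-t)^2$;
- the state $\pm$ is killed with probability $t^2\cosh^2\theta\ge t\sin^2\gamma$;
- the state $\pm$ moves to $z$ with probability at most $t$.

The mean lifetime is thus $O(1/t)$, and $\|\mathcal G\|=O(1/t)$. Since $\Psi\Psi^*=\mathcal G+\mathcal G^*-1$ (see (12) below), we get $\|\Psi\|^2=O(e^{2|\theta|})$.

It now suffices to show that $\Psi b=O(1)$ for local $b\in\mathcal H$. If $b$ is supported on $M$ sites, then $\mathcal T^Mb\in\operatorname{End}_0W$. On this space $\mathcal T$ multiplies $\sigma^\pm$ by a number of modulus at most $|\cos\gamma|$, and $\sigma^z$ by $1-t$.

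Write $T_M=T^0(1+K)$ with $T^0$ diagonal and $K=O(\sqrt t)$. Since $\operatorname{tr}_W[\sigma^z_W,K]=0$, we have $\ell_M(\sigma^z)=O(t)$. So the $\sigma^z$ component of $\mathcal T^Mb$ is $O(t)$, and $\mathcal G\mathcal T^Mb$ is bounded. ∎

### 3.3 Conservation

**Lemma 4.** *The charges (a)–(c) belong to $\mathcal Q$.*

*Proof.* Each $\dot L$ is tangent to a family of solutions of the Yang–Baxter equation. For the open chain on $M$ sites, Sutherland's identity [23] gives $[H,T_M]=\beta T_M-T_M\alpha$. Here $\alpha$ acts on $W$ and site 1, and $\beta$ on $W$ and site $M$. For $O=T_M^{-1}\dot T_M$ it follows that

$$[H,O]=[\alpha,O]+T_M^{-1}\dot\beta T_M-\dot\alpha .$$

Pair this with a traceless local $b$ in the bulk. The first and third terms give zero. The second tends to zero as the right end recedes, by absorption. So $X(\dot L)$ annihilates the class of $[H,b]$ for every local $b$. Local vectors form a core for the generator of the dynamics, so $X(\dot L)\in\mathcal Q$. ∎

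## 4 The end of the complementary series

Let $W$ be $W_r(\theta,c)$, or $\Lambda(\theta,\pm c)$ with $r=l/m$. Let $\varepsilon=p_r/2-c$ decrease to zero, and put $s=\sqrt\varepsilon$. Fix a compact interval $I$ of values of $\theta$.

**Proposition 5.** *In a suitable $\theta$-independent orthonormal basis, $W$ converges to the direct sum of its blocks $W_i(\theta)$. Let $\mathcal C$ be the traceless part of the commutant of this sum. For every $\xi\in\mathcal H$ there is a function $\chi(\xi;\cdot)\in L^2(I;\mathcal C)$ such that*

$$\Psi_W\xi\ \longrightarrow\ \bigoplus_i\Psi_{W_i}\xi+\chi(\xi;\theta)\otimes1\quad\text{in the norm of }L^2(I;\mathcal K_W).\tag{11}$$

We call $\chi$ the *source* of $\xi$. Convergence in norm is essential. It says that no part of $E(\xi)$ escapes into arbitrarily long Pauli strings.

*Proof.* We treat $W_r$ first.

**Step 1: the basis.** By Rellich's theorem [24],

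$$\check R(2ic)=U^*\operatorname{diag}(\varepsilon^{a_j}b_j)\,U,$$

where $U$ is unitary, $b_j>0$, both are analytic at $\varepsilon=0$, and $a_j\in\mathbb Z$. Taking $U$ to be the standard transformation built from the eigenprojections, it commutes with $S$ and with spin reversal. Call $a_j$ the *grade*, and conjugate $L$ by $\operatorname{diag}(s^{a_j}b_j^{1/2})U$.

The result $L_s$ is a multiple of a unitary matrix. It is bounded and meromorphic in $s$, hence analytic at $s=0$. Moreover $L_{-s}=JL_sJ$, with $J=\operatorname{diag}((-1)^{a_j})$. The limit $L_0$ is semisimple and has the character (4) or (5), so it is the sum of the blocks.

The matrix $J$ commutes with $L_0$ and $S$, so it is $\pm1$ on each block. The only isomorphic blocks are exchanged by spin reversal, which commutes with $J$. Hence $J$ commutes with $\mathcal C$.

Write $\operatorname{End}_0W=\mathcal P\oplus\mathcal D$. Here $\mathcal P$ is the sum of $\mathcal C$ and the maps between non-isomorphic blocks, and $\mathcal D$ is its orthogonal complement. We use the same letters for the projections. The limit $\mathcal T_0$ maps $1\otimes\mathcal H$ and $\mathcal D\otimes\mathcal K$ into $\mathcal D\otimes\mathcal K$. On the latter space its spectral radius is less than one, because the blocks are absorbing. Also $\mathcal T-\mathcal T_0=O(s)$.

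**Step 2: almost orthogonality in $\theta$.** Define a kernel $K$ on $\operatorname{End}_0W$ by

$$\langle y,K(\theta,\theta')y'\rangle=\langle\ell^\theta(y),\ell^{\theta'}(y')\rangle .$$

It is a positive operator on $L^2(I;\operatorname{End}_0W)$ of norm at most $|I|$. We claim that $\|\mathcal PK\mathcal P\|=O(\varepsilon)$.

Let $R(t)$, $t=\theta-\theta'$, be the $R$-matrix between $W=W_r(\theta,c)$ and $W'=W_r(\theta',c)$. It identifies the two orderings of their product, for which $\ell$ is isometric. Therefore

$$k_y(t):=\langle y,K(\theta,\theta')y\rangle=\langle R(t)^{-1}(y\otimes1)R(t),\,1\otimes y\rangle .$$

By positivity, it suffices to bound convolution by $k_y$ for unit vectors $y\in\mathcal P$ with $JyJ=\pm y$.

First let $1\le t\le2$. Then $R(t)$ is unitary, hence analytic at $s=0$, and $k_y(t)$ is even in $s$. Keep for a moment the original basis in $W'$. In that basis $R(t)$ is a fused product of $L$-operators of $W$. So it has a limit, whose entries lie in the algebra $\mathcal A$ generated by the entries of $L_0$.

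Passing to the new basis of $W'$ multiplies the grade-raising entries by positive powers of $s$. So the unitary limit $R_0$ never raises the grade of $W'$, and therefore preserves it. Hence $R_0\in\mathcal A\otimes\operatorname{End}W'$. This implies $\operatorname{tr}_W(R_0^{-1}yR_0)=0$ for $y\in\mathcal P$. By evenness, $k_y=O(\varepsilon)$ on $[1,2]$.

By Section 2.2, $k_y$ is a ratio of Laurent polynomials in $e^t$ of bounded degree. The only zeros of the denominator near the real axis are $t=\pm2i\varepsilon$, each of some fixed order $j$. The numerator is $O(\varepsilon)$ on $[1,2]$, hence on every compact subset of $\mathbb C$. Division with remainder gives, for bounded real $t$,

$$k_y(t)=O(\varepsilon)+\frac{\pi_\varepsilon(t/\varepsilon)}{((t/\varepsilon)^2+4)^j},$$

where $\pi_\varepsilon$ is a polynomial of degree less than $2j$. Since $|k_y|\le1$ on $\mathbb R$, its coefficients are bounded. The Fourier transform of the last term is then $O(\varepsilon)$ uniformly. This proves the claim. By positivity we also get $\|K\mathcal P\|=O(s)$.

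**Step 3: a uniform bound.** Let $\Pi$ be the projection onto $1\otimes\mathcal H$. Splitting $\ell(y)$ according to the position of its left end gives $\sum_{j\ge1}\mathcal T_\theta^j\Pi\mathcal T_{\theta'}^{*j}=K(\theta,\theta')\otimes\mathrm{id}$. Summing over two independent exponents, we obtain

$$\Psi_\theta\Psi_{\theta'}^*=\mathcal G_\theta K(\theta,\theta')+K(\theta,\theta')\mathcal G_{\theta'}^*-K(\theta,\theta').\tag{12}$$

This identity holds for any two absorbing lines.

Let $\mathcal G_0$ be the inverse of $1-\mathcal T_0$ on $\mathcal D\otimes\mathcal K$. The resolvent identity and Lemma 2 give

$$\mathcal P\mathcal G\mathcal D=\mathcal P\mathcal G(\mathcal T-\mathcal T_0)\mathcal G_0\mathcal D=O(1/s).$$

Therefore, as an operator on $L^2(I;\mathcal K_W)$,

$$\mathcal P\mathcal GK\mathcal P=(\mathcal P\mathcal G\mathcal P)(\mathcal PK\mathcal P)+(\mathcal P\mathcal G\mathcal D)(\mathcal DK\mathcal P)=O(1).$$

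By (12), the map $\mathcal P\Psi:\mathcal H\to L^2(I;\mathcal K_W)$ is bounded uniformly in $\varepsilon$. By (7), so is

$$\mathcal D\Psi\xi=(1-\mathcal D\mathcal T\mathcal D)^{-1}\mathcal D\mathcal T(\mathcal P\Psi\xi+1\otimes\xi).$$

It now suffices to prove (11) for local $\xi$.

**Step 4: local vectors.** Let $\xi$ be supported on $M$ sites, and let $\Phi$ be the restriction of $\mathcal T$ to $\operatorname{End}_0W$. Then

$$\Psi\xi=\sum_{0<j<M}\mathcal T^j(1\otimes\xi)+(1-\Phi)^{-1}v,\qquad v=\mathcal T^M(1\otimes\xi).$$

At $s=0$ the fixed space of the contraction $\Phi$ is $\mathcal C$, for every $\theta$, and $v\perp\mathcal C$.

Eliminate from $(1-\Phi)z=v$ the components orthogonal to $\mathcal C$. This leaves an equation $S_sz_{\mathcal C}=v_s$ on $\mathcal C$. Both $S_s$ and $v_s$ are analytic and vanish at $s=0$. They are even in $s$, since $J$ commutes with $\mathcal C$. The inverse of $S_s$ is a compression of $(1-\Phi)^{-1}$, so it is $O(s^{-2})$ by Lemma 2.

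Hence $z$, and with it $\Psi\xi$, converges uniformly on $I$. The limit solves (7) for $\mathcal T_0$, as does $\bigoplus\Psi_{W_i}\xi$. Their difference is a fixed vector of $\mathcal T_0$ of finite support, so it lies in $\mathcal C\otimes1$.

Finally consider $\Lambda$. Step 1 is explicit from (2), where one $f_j$ is an odd function of $s$. By (5) and Lemma 1, $\Psi_\Lambda$ is a partial trace of $\Psi_{W_{l/m}}$, which gives the uniform bound. Step 4 is unchanged. ∎

## 5 A Parseval identity for conserved charges

### 5.1 Invariance under the transfer matrix

Let $\mathcal Q'$ be the space of vectors fixed by $\Theta$ for all the lines $V_{1/2}(\theta)$.

**Lemma 6.** $\mathcal Q\subset\mathcal Q'$.

*Proof.* Put $\delta_2=i[H,\cdot\,]$, $\delta_B=i\sum_xx[h_{x,x+1},\cdot\,]$ and $\delta_{j+1}=[\delta_B,\delta_j]$. We use the boost property of the six-vertex model [25]. The $\delta_j$ are commuting derivations, generated by translation-invariant interactions of finite range. Conjugation by the transfer matrix, $\alpha_\theta b=\lim\operatorname{tr}_W(T^{-1}bT)$, satisfies

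$$\partial_\theta\alpha_\theta=\sum_{j\ge2}c_j\theta^{j-2}\delta_j\alpha_\theta\tag{13}$$

with constants $c_j$, as a power series acting on local observables.

Let $P_{\mathcal Q}$ be the projection onto $\mathcal Q$. We show by induction that $P_{\mathcal Q}[\delta_jb]=0$ for all local $b$. The case $j=2$ is clear. Assume the case $j$, so that $e^{w\delta_j}$ acts trivially on $\mathcal Q$.

For $g=\tau^xe^{t\delta_2}e^{w\delta_j}$ we have $\delta_Bg=g(\delta_B+x\delta_2+t\delta_3+w\delta_{j+1})$. Since $\operatorname{tr}\circ\,\delta_B=0$, traceless local $a,b$ satisfy

$$x\,\partial_t\langle a,gb\rangle+t\langle a,g\delta_3b\rangle+w\langle a,g\delta_{j+1}b\rangle=-\langle\delta_Ba,gb\rangle-\langle a,g\delta_Bb\rangle .$$

The Lieb–Robinson bound [26] justifies these identities and their summation over $x$. The summed right side is a combination of inner products in $\mathcal H$, so it is bounded. The sum $\sum_x|\langle a,gb\rangle|^2$ is also bounded. Cauchy–Schwarz inside the light cone then gives $\sum_xx\langle a,gb\rangle=O(w^{3/2})$ for $0\le t\le w$.

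Sum over $x$, integrate over $t\in[0,w]$, divide by $w^2$ and let $w\to\infty$. The mean ergodic theorem yields

$$\tfrac12P_{\mathcal Q}[\delta_3b]+P_{\mathcal Q}[\delta_{j+1}b]=0 .$$

This proves the case $j+1$, first for $j=2$ and then in general.

For $\xi\in\mathcal Q$, the function $\langle[b],\Theta\xi\rangle=\langle[\alpha_\theta b],\xi\rangle$ is real analytic in $\theta$. Its Taylor series at zero can be computed termwise, since $\mathcal T=O(\theta)$ on $\mathcal K_W$. By (13) the function is constant, and $\Theta=1$ at $\theta=0$. ∎

### 5.2 Harmonic functions

Write $\chi_r$ for the source belonging to $W_r$. It is defined for almost every real $\theta$.

**Proposition 7.** *Every $\xi\in\mathcal Q'$ is fixed by $\Theta$ for all $V_r(\theta)$ and $W_r(\theta,c)$. There are positive integrable functions $\rho_r$, independent of $\xi$, such that*

$$\|\xi\|^2=\sum_{r\in\mathcal F}\int_{\mathbb R}\rho_r(\theta)\,\|\chi_r(\xi;\theta)\|^2\,d\theta .\tag{14}$$

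*Proof.* Consider $V_r(u_1)\otimes V_r(u_2)$. It is absorbing on the connected set formed by $\mathbb R^2$ and the pairs $(u,\bar u)$ with $|\operatorname{Im}u|<p_r/2$. So $E$, $x$ and (9) are holomorphic near this set, and identities valid on $\mathbb R^2$ continue to the complementary series.

Suppose that all $V_r(\theta)$ fix $\xi$. By Lemma 1 and continuation, so do all $W_r(\theta,c)$. Pass to the boundary in (9), using (11). For almost every $\theta$ this gives

$$\xi=\sum_i\frac{\dim W_i}{\dim W}\,\Theta_{W_i}\xi .$$

The $\Theta_{W_i}$ are isometries, so each of them fixes $\xi$. By (4) and continuity, all $V_{n+k}(\theta)$ fix $\xi$ if all $V_{n-k}(\theta)$ do. The first assertion follows by induction along $\mathcal F$.

Let $e_r(\theta)$ and $h_r(\theta+ic)$ be the values of $E(\xi)$ for $V_r(\theta)$ and $W_r(\theta,c)$. On $\mathbb R^2$ we have $E=e_r(u_1)+e_r(u_2)$. Hence $\partial_1\partial_2E=0$ everywhere. Therefore $h_r$ is a non-negative harmonic function on the strip. It is even in $c$ and equals $2e_r$ on the real axis.

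By Proposition 5, $h_r$ converges in $L^1_{\rm loc}$ to the boundary value

$$\begin{aligned}B_r&=\Big(1-\frac{k^2}{n^2}\Big)(e_{n-k}+e_{n+k})+\frac{k^2}{n^2}\,h_k(\cdot+i\eta_r/2)+\|\chi_r\|^2\qquad(r\ne l/m),\\ B_{l/m}&=\frac2m\,(n'e_{n'}+n''e_{n''})+\|\chi_{l/m}\|^2 .\end{aligned}\tag{15}$$

Functions with denominator 1 are zero. By the Herglotz representation, $h_r$ is the Poisson integral of $B_r$ plus non-negative multiples of $e^{\pm\pi\theta/p_r}\cos(\pi c/p_r)$.

Lemma 3 gives $e_{1/2}=o(e^{2|\theta|})$. By (15) and Harnack's inequality, each $e_r$ dominates a constant multiple of its successor. So the same estimate holds for every $r$, and for $h_r$ on every horizontal line inside the strip. Since $\pi/p_r>2$, the exponential terms are absent.

Thus (15) has the form

$$B=\mathsf M*B+\|\chi\|^2,\tag{16}$$

where $\mathsf M$ is an irreducible matrix of non-negative even kernels. Put $\mathsf M(\kappa)=\int\mathsf M(\theta)e^{\kappa\theta}d\theta$. The corresponding transform of the Poisson kernel is $\cos\kappa c/\cos(\kappa p_r/2)$, so $\mathsf M(\kappa)$ is finite for $0\le\kappa\le2$.

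Let $\eta_0$ be whichever of $\gamma$ and $\gamma-\pi$ is smaller in absolute value. Set

$$w_r=\cos\frac{\kappa\eta_r}2-\frac1n\cot\frac{\kappa\eta_0}2\,\sin\frac{\kappa\eta_r}2,\qquad \beta_r(\kappa)=2w_r\cos\frac{\kappa p_r}2 .$$

The addition formulas show that $e_r=w_re^{\kappa\theta}$ solves (15) without sources, provided the formula is also used for $0/1$ and $1/1$. At one of these two fractions $w$ vanishes. At the other it equals $\sin(\kappa\pi/2)/\sin(\kappa|\eta_0|/2)$. That fraction occurs in (15) only once, as $n-k$ for $r=1/2$. Hence $(1-\mathsf M(\kappa))\beta(\kappa)$ is non-negative and non-zero for $0\le\kappa<2$, and vanishes at $\kappa=2$.

We have $\beta(0)>0$, so $\mathsf M(0)$ has spectral radius less than one. Pairing with a left Perron–Frobenius vector shows that the spectral radius never equals one for $\kappa<2$. By continuity it stays below one, and so $\beta(\kappa)>0$. In the limit, $\beta(2)$ is a non-negative fixed vector of $\mathsf M(2)$ with $\beta_{l/m}(2)>0$. By irreducibility, $\beta(2)>0$.

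The function $\mathsf M*B$ is continuous and $o(e^{2|\theta|})$. For every $\delta>0$ it is therefore bounded by $\delta\beta(2)\cosh2\theta+C_\delta\beta(0)$. Convolution with $\mathsf M$ fixes the first term, and its iterates send the second to zero. Iterating (16) gives

$$B=\sum_{j\ge0}\mathsf M^{*j}*\|\chi\|^2 .$$

Finally, $\|\xi\|^2=e_{1/2}(0)$ is half the Poisson integral of $B_{1/2}$ at the origin. This is (14). ∎

## 6 Proof of the theorem

By Lemmas 4 and 6, the span of (a)–(c) lies in $\mathcal Q\subset\mathcal Q'$. It remains to show that a vector $\xi\in\mathcal Q'$ orthogonal to this span vanishes.

All our constructions commute with rotations about the $z$-axis. So we may assume that $\xi$ changes the total spin by a definite amount, which we call its weight. By Section 2.3, the spaces $\mathcal C$ contain only weight zero, with one exception. For $r=l/m$ and even $l$, there is also a one-dimensional subspace of each weight $\pm m$. By (14), no other weights occur in $\mathcal Q'$.

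### 6.1 Charges which preserve the spin

Let $\xi$ have weight zero. We first show that it is fixed by $\Theta'$, the isometry of any line $\Lambda'=\Lambda(\theta',c')$ with $|c'|<\pi/2m$.

Let $W=W_r(\theta,c)$. The lines $W\otimes\Lambda'$ and $\Lambda'\otimes W$ are irreducible and unitary, and have the same character. So they are related by a spin-preserving unitary $R$. The same holds with $V_{1/2}(\theta)$ in place of $W$, which shows that $\Theta'$ preserves $\mathcal Q'$.

For $y\in\mathcal C$ of weight zero, Lemma 1 gives

$$\langle y,\varrho_W(\Theta'\xi)-\varrho_W(\xi)\rangle=\langle y-R^{-1}yR,\ \varrho_{W\otimes\Lambda'}(\xi)\rangle .$$

Let $c\to p_r/2$. Any limit point of $R$ preserves each $W_i\otimes\Lambda'$, because these lines are irreducible and differ in dimension or in the centre of their spin. So $y-R^{-1}yR\to0$, uniformly on $I$. The second argument is bounded in $L^2(I)$, by Lemma 1 and Proposition 5. Hence $\Theta'\xi$ and $\xi$ have the same sources, and (14) gives $\Theta'\xi=\xi$.

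The charges (a) and (b) are anti-Hermitian. So $x(\xi)=0$ for all $V_r(\theta)$ and $\Lambda(\theta,c)$. By Lemma 1 and continuation, $x(\xi)$ also vanishes for the complementary series and for all blocks.

Now take a family with two blocks: either $W_r$ with $r\ne l/m$, or $\Lambda$. The source acts on the blocks by scalars $\chi^{(1)},\chi^{(2)}$. Let $d_i$ be their dimensions, and let $\mu_i=\operatorname{tr}(L^{-1}\partial_\theta L)$ on $W_i$. Tracelessness and the limit of (10) give

$$d_1\chi^{(1)}+d_2\chi^{(2)}=0,\qquad d_1\mu_1\chi^{(1)}+d_2\mu_2\chi^{(2)}=0 .$$

So the source vanishes almost everywhere unless $\mu_1\equiv\mu_2$.

To exclude this, use $\det L_n(u)=\sinh^{n+1}(u+\frac{in\gamma}2)\sinh^{n-1}(u-\frac{in\gamma}2)$, and put $\omega_j=\sin j\gamma/(\cosh2u-\cos j\gamma)$. For the blocks in (4),

$$\mu_1-\mu_2=\frac{in}k\Big(\frac{\omega_{n+k}}{n+k}-\frac{\omega_{n-k}}{n-k}\Big).$$

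Since $0<k<n<m$, the function $\omega_{n-k}$ is non-zero, and $\omega_{n+k}$ does not share its poles. For $\Lambda$ the difference is $\pm i(1/n'+1/n'')\omega_\nu$, which is also non-zero.

Hence $\chi_r=0$ for $r\ne l/m$, and the sources of $\Lambda$ vanish at both ends of its range. Since $\xi$ is fixed by $\Lambda$, (5) and Lemma 1 give

$$h_{l/m}(\theta+ic)=E_{\Lambda(\theta,c)}(\xi)+E_{\Lambda(\theta,-c)}(\xi)\ \longrightarrow\ \frac2m(n'e_{n'}+n''e_{n''}).$$

Comparison with (15) shows that $\chi_{l/m}=0$. By (14), $\xi=0$.

### 6.2 Charges which change the spin

Let $l$ be even, so that $m=N$ is odd. By spin reversal we may assume that $\xi$ has weight $m$. Its only source is then a scalar function $\chi(\xi;\theta)$. We determine the form of the source of $Y=Y^+(u)$, for real $u$.

Denote the line $V_{l/m}(u)$ by $0$. The trace of $L^{-1}\dot L$ over a site vanishes, because an $m$-dimensional line has no endomorphism of weight $m$. So the restriction of the extensive observable $Y$ to $M$ sites is $Y_M=\operatorname{tr}_0(T_M^{-1}\dot T_M)$.

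Let $W=W_{l/m}(\theta,c)$. Fusion gives $R=R_{0W}$ and its semi-cyclic variation $\dot R$. Let the line $0$ cross first $W$ and then $M$ sites, and write the resulting logarithmic derivative as $1\otimes Y_M+Z_M$. Then $\operatorname{tr}_WZ_M=0$ and $\|Z_M\|=O(M)$.

The Yang–Baxter equation moves $W$ past site 1. Tracing out that site gives $Z_{M-1}=\mathcal T(Z_M+1\otimes Y)$, with all sites beyond $M$ traced out of $Y\in\mathcal H$. Iterating this and using absorption, we find

$$\varrho_W(Y)=Z_0=\operatorname{tr}_0(R^{-1}\dot R).$$

It follows that $\chi(Y^+(u);\theta)=g(\theta-u)$, where $g(t)$ is a rational function of $e^t$.

The shift $u\to u+i\pi$ conjugates $Z_0$ by $(-1)^S$. As $m$ is odd, $g(t+i\pi)=-g(t)$. So at each end of the real axis $g$ behaves like an odd power of $e^t$. By (15) and the growth bound in Section 5.2, $g$ is locally square integrable and $\int_t^{t+1}|g|^2=o(e^{2|t|})$. Hence $g$ has no real poles, and $g(t)=O(e^{-|t|})$.

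Next we show that $g\ne0$. By (14), it suffices that $Y_m\ne0$ for large $u$. Put $\Xi(y)=\langle\uparrow|L^{-1}yL|\downarrow\rangle$. The matrix element $\langle\uparrow\cdots\uparrow|Y_m|\downarrow\cdots\downarrow\rangle$ is a non-zero multiple of $\operatorname{tr}\Xi^{m-1}(|0\rangle\langle m-1|)$. Every term of this trace contains each $f_j$ once. Omitting these factors, the leading order of $\Xi$ as $u\to\infty$ is proportional to

$$|i\rangle\langle j|\ \mapsto\ q^i\,|i\rangle\langle j-1|-q^{j+1}\,|i+1\rangle\langle j| .$$

By induction on $j$, the $j$-th power of this map sends $|i\rangle\langle i+j|$ to a matrix whose diagonal entries sum to $q^{ij}\prod_{t=1}^j(1-q^{2t})$. For $j=m-1$ this is not zero.

Finally, polarizing (14) gives

$$0=\langle Y^+(u),\xi\rangle=\int\overline{g(\theta-u)}\,\rho_{l/m}(\theta)\,\chi(\xi;\theta)\,d\theta\qquad(u\in\mathbb R).$$

The function $\rho_{l/m}\chi$ is integrable. The Fourier transform of $g$ is analytic and not identically zero. Hence $\chi=0$, and $\xi=0$ by (14). This completes the proof of the theorem. ∎

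## 7 A simple example: $N=3$

For $q=e^{2\pi i/3}$ we have $\mathcal F=(1/2,\,2/3)$. The theorem says that all conservation laws come from the six-vertex transfer matrix and the three-dimensional auxiliary spaces. Equations (15) read

$$B_{1/2}=\tfrac34\,e_{2/3}+\|\chi_{1/2}\|^2,\qquad B_{2/3}=\tfrac43\,e_{1/2}+\|\chi_{2/3}\|^2 .$$

As a check, take the magnetization $\xi=\sigma^z/2$. Spin conservation shows that $\Psi\xi=S\otimes1$ solves (7). So $e_{1/2}=\frac14$, $e_{2/3}=\frac23$ and $B_r=2e_r$. The source is the mean spin of each block. Thus $\chi_{1/2}=0$, while $\chi_{2/3}$ equals $\pm\frac32$ on two blocks of dimension 2 in a space of dimension 9. This gives $\|\chi_{2/3}\|^2=1$, and both equations hold.

## 8 Conclusions

At infinite temperature, the fused transfer matrices and the auxiliary matrices of [2] account for every translation-invariant conservation law of the infinite XXZ chain at a root of unity with $m\ge3$. The distinction between odd and even $N$, which arises in [2] as a condition for the existence of intertwiners, is a property of the dynamics itself. The two spin-changing parameters present for odd $N$ give exactly the charges $Y^\pm$. For even $N$, no translation-invariant charge changes the spin.

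The theorem does not cover staggered charges, which live at momentum $\pi$. Its proof uses the fact that the infinite-temperature state is a product state. An extension to finite temperature would require a substitute for the form $E$ in a Gibbs state.
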